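\documentclass[a4paper]{article}
\usepackage{amsthm,amssymb,amsmath,enumerate}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{problem}{Problem}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F_2}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fa}{\mathfrak a}
\newcommand{\eps}{\varepsilon}
\newcommand{\tphi}{\tilde\phi}

\begin{document}

\title{On periodic groups and Hamiltonian diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
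Let $G$ be a group of Hamiltonian diffeomorphisms of $\CP^n$ in which every element has finite order. We prove that $G$ has an abelian normal subgroup $A$ such that every element of $G/A$ has order at most $C^n$, where $C$ is an absolute constant.

This answers the Burnside problem of Ghys and Farb for $\Ham(\CP^n)$, in every dimension, for residually finite groups and for $p$-groups with $p$ large. Groups all elements of which have small order are not covered.

The proof rests on a Margulis lemma for the spectral norm. For groups of bounded exponent this lemma holds on every closed monotone symplectic manifold.
\end{abstract}

\section{Introduction}

A group is \emph{periodic} if each of its elements has finite order. Burnside \cite{Bur} asked whether a finitely generated periodic group must be finite. The answer is no in general \cite{Gol,NA}, but it is yes for linear groups: Schur \cite{Schur} proved that every periodic subgroup of $GL(d,\C)$ has an abelian normal subgroup of finite index. Ghys and Farb asked whether the answer is also yes for groups acting faithfully on a compact connected manifold, see \cite[Question~13.2]{Fis} and \cite[Question~1.2]{HKR}.

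Guelman \& Liousse \cite{GL} confirmed this for orientable surfaces of genus at least 2, and for $C^1$ actions with a finite orbit. In the symplectic category, Rebelo \& Silva \cite{RS} treated 4-manifolds whose fundamental class is a product of classes of degree one. For many symplectic manifolds $M$ the group $\Ham(M)$ of Hamiltonian diffeomorphisms has no torsion at all \cite{AS,Pol}. None of this applies to $\CP^n$, which is simply connected and carries an action of $PU(n+1)$. The closest result to ours is due to Hurtado, Kocsard \& Rodr\'iguez Hertz \cite{HKR}, who proved that finitely generated subgroups of $\Ham(\CP^1)$ of bounded exponent are finite. Their proof uses the uniformization theorem, which ties it to surfaces.

Our main result is a version of Schur's theorem that holds in every dimension. We let $C:=2\cdot 10^9$, and make no attempt to optimise this.

\begin{theorem}\label{main}
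Every periodic subgroup $G$ of $\Ham(\CP^n)$ has an abelian normal subgroup $A$ such that every element of $G/A$ has order at most $C^n$.
\end{theorem}

\begin{corollary}\label{cor}
A finitely generated periodic subgroup $G$ of $\Ham(\CP^n)$ is finite if any of the following holds:
\begin{enumerate}[(A)]
\item\label{cA} no element of $G$ has prime order at most $C^n$;
\item\label{cB} $G$ is residually finite;
\item\label{cC} $2\le n\le 4$, and some element of $G$ has order greater than $C^n$.
\end{enumerate}
\end{corollary}

In case (\ref{cA}) the group is even abelian. In particular, for a prime $p>C^n$, every Hamiltonian action of a $p$-group on $\CP^n$ has abelian image. This includes free Burnside groups and Tarski monsters of exponent $p$, as well as groups of unbounded exponent. The bound in Theorem~\ref{main} has to grow faster than any polynomial, because of the symmetric groups $S_{n+1}\subset PU(n+1)$.

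For finite subgroups of $\Ham(M)$ more is known: by a theorem of Mundet i Riera \cite{Mun}, they have abelian subgroups of bounded index. This does not imply Theorem~\ref{main}, since all finite subgroups of an infinite periodic group may be cyclic.

\medskip
We obtain $A$ as the subgroup generated by the elements that are small in the \emph{spectral norm} $\gamma$; see Sections~\ref{defs} and~\ref{prel} for definitions and normalisations.

\begin{theorem}\label{marg}
Let $M$ be a closed monotone symplectic manifold and $G$ a periodic subgroup of $\Ham(M)$. Suppose that $G$ has bounded exponent, or that $M=\CP^n$. Then any two elements $x,y\in G$ with $\gamma(x),\gamma(y)\le 10^{-9}$ commute.
\end{theorem}

These results fall short of a full answer to the question of Ghys and Farb for $\Ham(\CP^n)$. Our method needs small elements, and a group in which all orders are small has none. Thus I do not know the answer to

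\begin{problem}
Is every finitely generated subgroup of $\Ham(\CP^2)$ of exponent $7$ finite?
\end{problem}

Only Lemma~\ref{thin} is specific to $\CP^n$, which suggests

\begin{problem}
Does Theorem~\ref{main} hold for every closed monotone $M$, with a bound depending on $M$?
\end{problem}

\subsection{Proof ideas}

Recall the Frobenius--Bieberbach proof of Jordan's theorem on finite subgroups of $U(d)$. It uses the operator norm, and the fact that a commutator of two matrices close to the identity is closer still. Iterating this shows that such elements commute. Moreover, by applying the pigeonhole principle to eigenvalues, every matrix has a bounded power close to the identity.

We carry out this argument with $\gamma$ in place of the operator norm. The role of the eigenvalues of $\phi$ is played by the actions of its fixed points. If $\phi$ has finite order, then none of these actions is cancelled in Floer homology. For prime orders this is due to Atallah \& Shelukhin \cite{AS}, and we derive it for all orders, as they do, from a Smith inequality for barcodes. It follows that $\gamma(\phi^m)=m\gamma(\phi)$ as long as the right hand side is less than $1/2$. On $\CP^n$ it also follows that $\gamma(\phi)$ can be read off the actions, so the pigeonhole principle applies. Ginzburg \& G\"urel \cite{GG} used actions in a similar way to prove that pseudo-rotations of $\CP^n$ are $\gamma$-recurrent.

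The estimate for commutators of matrices comes from the ring structure, for which we have no substitute. Instead we use the Polymath theorem \cite{Poly} that a group with a norm satisfying $|g^m|=m|g|$ for all $m\ge1$ is abelian. Our norm satisfies this only in a bounded range, but their proof, run for a bounded time, still shows that commutators of small elements are smaller (Section~\ref{comm}). This suffices for groups of bounded exponent.

If the exponent is unbounded, then iterated commutators could converge to the identity without reaching it. In this case we complete $G$ and construct a Lie algebra as in the solution of Hilbert's fifth problem \cite{Tao}. Local compactness is not available, but the pigeonhole principle bounds the dimension of abelian subalgebras, and a root space decomposition then shows that the Lie algebra is finite dimensional (Section~\ref{lie}). Schur's theorem, applied to the adjoint representation, completes the proof.

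\section{Definitions}\label{defs}

\subsection{Norms on groups}

We write $[x,y]:=xyx^{-1}y^{-1}$. A group has \emph{bounded exponent} if it satisfies a law $g^N=1$ with $N\ge1$.

A \emph{norm} on a group $G$ is a function $|\cdot|:G\to[0,\infty)$ vanishing exactly at $1$, such that $|g^{-1}|=|g|=|hgh^{-1}|$ and $|gh|\le|g|+|h|$. The metric $d(g,h):=|g^{-1}h|$ is then invariant under left and right multiplication, and so
$$d(g_1\cdots g_m,h_1\cdots h_m)\le\sum_i d(g_i,h_i)\quad\text{and}\quad |[x,y]|\le 2\min(|x|,|y|).$$

We call a norm \emph{locally homogeneous} if $|g^m|=m|g|$ whenever $m\ge1$ and $m|g|<1/2$. In this case
\begin{equation}\label{nss}
\text{every $g\ne1$ has a power of norm at least $1/4$.}
\end{equation}
We call a norm \emph{$n$-thin} if for every $g\in G$ and every integer $Q\ge1$, any list of $Q^n+1$ powers of $g$ has two entries at distance at most $2/Q$.

The \emph{ultrapower} $G^*$ is the group of bounded sequences $(g_i)$ in $G$, modulo those with $\lim|g_i|=0$, with norm $\lim|g_i|$. Here limits are taken along a fixed non-principal ultrafilter. Like every ultralimit of metric spaces, $G^*$ is complete. Both of the above properties are preserved under limits, so they pass from $G$ to $G^*$ and to the completion of $G$.

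\subsection{Hamiltonian diffeomorphisms}

All diffeomorphisms are smooth. A closed connected symplectic manifold $(M,\omega)$ is \emph{monotone} if $[\omega]$ and $c_1$ are non-zero and positively proportional on $\pi_2(M)$. We always scale $\omega$ so that $\omega(\pi_2(M))=\Z$, and we give $\CP^n$ the Fubini--Study form.

A \emph{lift} $\tphi$ of $\phi\in\Ham(M)$ is a preimage of $\phi$ in the universal cover of $\Ham(M)$. Generate it by a Hamiltonian of mean zero. A fixed point of $\phi$ is \emph{contractible} if its trajectory is a contractible loop. The \emph{action spectrum} $\Spec(\tphi)\subset\R$ is the set of actions of such loops with respect to all capping discs; see \cite[Chapter~12]{MS}.

We will use the following standard facts. The spectrum is invariant under adding integers, and choosing another lift translates it. Actions are multiplied by $m$ under $m$-fold iteration, so $m\,\Spec(\tphi)\subseteq\Spec(\tphi^m)$ for $m\in\Z$. We let $\ell(\phi)$ denote the length of a shortest closed arc of $\R/\Z$ containing $\Spec(\tphi)/\Z$.

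If $\phi$ has finite order, then it preserves a Riemannian metric. Hence its fixed point set $\Fix(\phi)$ is \emph{clean}: it has finitely many components, each a closed submanifold with tangent spaces $\ker(d\phi-1)$. These components are symplectic, and the action is constant modulo $\Z$ on each component consisting of contractible fixed points.

\section{Preliminaries}\label{prel}

In this section and the next $M$ is monotone, and Floer homology has coefficients in $\F$.

\subsection{Spectral invariants}

Floer theory assigns a \emph{spectral invariant} $c(a,\tphi)\in\R$ to each lift $\tphi$ and each non-zero homogeneous class $a$ in the quantum homology of $M$. The unit of this ring is $[M]$.

\begin{theorem}[{\cite{Oh,Schw}, see also \cite[Chapter~12]{MS}}]\label{spec}
Spectral invariants have the following properties.
\begin{enumerate}[(i)]
\item $c(a,\tphi)\in\Spec(\tphi)$; in particular $c(a,1)\in\Z$.
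\item $c(a*b,\tphi\tilde\psi)\le c(a,\tphi)+c(b,\tilde\psi)$ whenever $a*b\neq0$.
\item $c(a,\cdot)$ is $1$-Lipschitz in the uniform norm of the Hamiltonian.
\item The formula $\gamma(\phi):=\inf_{\tphi}\bigl(c([M],\tphi)+c([M],\tphi^{-1})\bigr)$, where $\tphi$ ranges over the lifts of $\phi$, defines a norm on $\Ham(M)$.
\end{enumerate}
\end{theorem}

The non-zero homogeneous quantum homology classes of $\CP^n$ are the powers $u^j$, $j\in\Z$, of the hyperplane class. Let $c_j:=c(u^j,\tphi)$.

\begin{theorem}[{\cite{EP,Sei}, see also \cite{KS}}]\label{cpn}
For $M=\CP^n$ the sequence $(c_j)$ is non-increasing, it satisfies $c_{j+n+1}=c_j-1$, and $\gamma(\phi)=\min_j(c_j-c_{j+n})$.
\end{theorem}

The last formula combines the duality $c([M],\tphi^{-1})=-c_n$ with Seidel's representation: changing the lift shifts the index $j$ and adds a constant, and every shift is realised by a loop in $PU(n+1)$.

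\subsection{Barcodes}

Suppose $\psi\in\Ham(M)$ is non-degenerate, and choose a lift. Its filtered Floer homology is described by a \emph{barcode} \cite{PS,UZ}. This is a multiset of intervals, invariant under integer translations, whose endpoints lie in the spectrum. It has the following properties.

Up to translation there are $B:=\dim H_*(M;\F)$ infinite bars, and their left endpoints are spectral invariants. If $K$ is the number of finite bars up to translation, then $\psi$ has $B+2K$ contractible fixed points. If $I$ is a bounded interval with endpoints outside the spectrum, then the dimension of the Floer homology $HF^I$ in the action window $I$ is the number of bars with exactly one endpoint in $I$. Finally, the length of the longest finite bar is a Lipschitz function of the Hamiltonian in the uniform norm.

Let $\beta(\psi)$ be the total length of the $K$ finite bars. The following Smith inequality of Shelukhin builds on work of Seidel \cite{Sei2}.

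\begin{theorem}[{\cite[Theorem~D]{She}}]\label{smith}
If $\psi$ and $\psi^2$ are non-degenerate, then $\beta(\psi^2)\ge2\beta(\psi)$.
\end{theorem}

We also need Po\'zniak's computation of local Floer homology.

\begin{theorem}[\cite{Poz}]\label{poz}
Suppose $\Fix(\phi)$ is clean, and let $I$ be an open interval around $s\in\Spec(\tphi)$ whose closure contains no other point of the spectrum. Then for every sufficiently $C^\infty$-small non-degenerate perturbation of the Hamiltonian we have $HF^I\cong\bigoplus_F H_*(F;\F)$. Here $F$ ranges over the components of contractible fixed points whose action is $s$ modulo $\Z$.
\end{theorem}

\subsection{Periodic groups}

Besides the theorems of Schur and of Hurtado, Kocsard \& Rodr\'iguez Hertz stated in the introduction, we use the following results. They are only needed for Corollary~\ref{cor}.

\begin{theorem}\label{groups}\leavevmode
\begin{enumerate}[(i)]
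\item\label{zel} A finitely generated residually finite group of bounded exponent is finite (the restricted Burnside problem, see \cite{Zel}).
\item\label{msu} An elementary abelian $p$-group acting faithfully on a closed connected manifold is finite \cite{MSu}.
\item\label{orb} A finitely generated periodic group of diffeomorphisms of a closed connected manifold is finite if it has a finite orbit \cite[Theorem~3]{GL}.
\end{enumerate}
\end{theorem}

\section{From fixed points to norms}\label{fix}

In this section we prove that $\gamma$ is locally homogeneous on periodic subgroups of $\Ham(M)$, and $n$-thin if $M=\CP^n$. Theorems~\ref{main} and~\ref{marg} need no further symplectic geometry.

\begin{lemma}\label{vis}
If $\phi\in\Ham(M)$ has finite order, then every element of $\Spec(\tphi)$ is a spectral invariant of $\tphi$. Moreover, the $\F$-Betti numbers of the set of contractible fixed points of $\phi$ sum to $B$.
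\end{lemma}
\begin{proof}
Let $q$ be the order of $\phi$. Choose a $\phi$-invariant Morse function $f$ of mean zero, which exists by \cite{Was}. Its Hamiltonian flow $\theta_t$ commutes with $\phi$. For small $t>0$ the fixed points of $\theta_{qt}$ are the critical points of $f$, and they are non-degenerate. As $(\phi^m\theta_t)^q=\theta_{qt}$, each $\phi^m\theta_t$ is non-degenerate too, and it fixes only critical points of $f$. Thus the number of its finite bars up to translation stays bounded as $t\to0$. So do their lengths, and hence
$$b(m):=\limsup_{t\to0^+}\beta(\phi^m\theta_t)<\infty.$$
Since $(\phi^m\theta_t)^2=\phi^{2m}\theta_{2t}$, Theorem~\ref{smith} yields $b(2m)\ge2b(m)$. But $b$ has period $q$, so it is bounded, and therefore $b=0$.

Now let $s$ and $I$ be as in Theorem~\ref{poz}. As $t\to0$, the lengths of the finite bars of $\phi\theta_t$ tend to $0$, and their endpoints approach $\Spec(\tphi)$. So for small $t$ no finite bar has exactly one endpoint in $I$. It follows that the number of infinite bars starting in $I$ is $\sum_F\dim H_*(F;\F)>0$. In particular, some spectral invariant of the perturbation is arbitrarily close to $s$. By Theorem~\ref{spec}~(i) and~(iii), the corresponding spectral invariant of $\tphi$ equals $s$. Summing our count over all $s$ modulo $\Z$ proves the second statement.
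\end{proof}

\begin{lemma}\label{homog}
The norm $\gamma$ is locally homogeneous on every periodic subgroup of $\Ham(M)$.
\end{lemma}
\begin{proof}
Let $\phi$ have finite order. Given a lift, put $c_+:=c([M],\tphi)$ and $c_-:=-c([M],\tphi^{-1})$. Both numbers lie in $\Spec(\tphi)$. Two applications of Theorem~\ref{spec}~(ii) give $c_-\le c(a,\tphi)-c(a,1)\le c_+$ for every $a$. Hence $\Spec(\tphi)\subseteq[c_-,c_+]+\Z$ by Lemma~\ref{vis}. As this holds for every lift, we obtain
\begin{equation}\label{lg}
\ell(\phi)\le\gamma(\phi).
\end{equation}
Suppose $m\gamma(\phi)<1/2$, and choose the lift so that $m(c_+-c_-)<1/2$. Then $mc_+$ and $mc_-$ lie in $\Spec(\tphi^m)$, and their distance in $\R/\Z$ is $m(c_+-c_-)\ge m\gamma(\phi)$. Applying \eqref{lg} to $\phi^m$ yields $\gamma(\phi^m)\ge m\gamma(\phi)$. The converse is the triangle inequality.
\end{proof}

\begin{lemma}\label{thin}
The norm $\gamma$ is $n$-thin on every periodic subgroup of $\Ham(\CP^n)$.
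\end{lemma}
\begin{proof}
Let $\phi$ have finite order. All its fixed points are contractible, and $\Spec(\tphi)=\{c_j\mid j\in\Z\}$ by Lemma~\ref{vis}. Since $c_j-c_{j+n}=1-(c_{j+n}-c_{j+n+1})$, Theorem~\ref{cpn} says that $1-\gamma(\phi)$ is the length of the largest gap in the spectrum. In other words,
\begin{equation}\label{eq}
\gamma(\phi)=\ell(\phi)\quad\text{for every $\phi$ of finite order.}
\end{equation}

We claim that for every $m\in\Z$, each component of $Y:=\Fix(\phi^m)$ contains a fixed point of $\phi$. Recall that the Lefschetz number of a diffeomorphism of finite order equals the Euler characteristic of its fixed point set. As $\phi$ is homotopic to the identity, this gives $\chi(Y)=\chi(\Fix(\phi))=n+1$. By Lemma~\ref{vis} we have $\dim H^*(Y;\Q)\le n+1$, so this cohomology has dimension exactly $n+1$ and lies in even degrees. The Lefschetz number of $\phi|_Y$ is $\chi(\Fix(\phi))=n+1$. It is also a sum of $n+1$ roots of unity, so $\phi$ acts trivially on $H^*(Y;\Q)$. Thus $\phi$ preserves each component of $Y$ and has positive Lefschetz number on it, which proves our claim.

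It follows that $\Spec(\tphi^m)=\{mc_0,\ldots,mc_n\}+\Z$. Partition $(\R/\Z)^n$ into $Q^n$ boxes of side $1/Q$, and assign to $k\in\Z$ the box containing $\bigl(k(c_i-c_0)\bigr)_{1\le i\le n}$. Among any $Q^n+1$ integers, two, say $k$ and $k'$, are assigned the same box. Then $\ell(\phi^{k-k'})\le2/Q$, and \eqref{eq} completes the proof.
\end{proof}

\section{From homogeneity to small commutators}\label{comm}

In this section $G$ is any group with a locally homogeneous norm. We fix $\eps:=10^{-9}$, so that $200\eps^{1/3}=1/5$. The proof of the following lemma is the argument of \cite{Poly}, in which we keep track of the powers used and of the resulting errors.

\begin{lemma}\label{poly}
For every $x,y\in G$ we have $|[x,y]|\le200\,|x|\,|y|^{1/3}$.
\end{lemma}
\begin{proof}
We may assume that $0<|x|\le|y|$, because $|[x,y]|=|[y,x]|$, and $|x||y|^{1/3}\le|y||x|^{1/3}$ in that case. Let $c:=[x,y]$. Since $|c|\le2|x|$, we may also assume that $40|y|^{1/3}\le1$. Put $K:=\lceil|y|^{-2/3}\rceil\le2|y|^{-2/3}$. Then $20K|x|\le1$, and so
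$$r:=\Bigl\lfloor\frac1{20K|x|}\Bigr\rfloor\ge\frac1{40K|x|}.$$
Let $f(m,k):=|x^mc^k|$. We claim that for all integers with $|m|\le2K$ and $|k|\le K$,
\begin{equation}\label{sub}
f(m,k)\le\frac{f(m-1,k)+f(m+1,k-1)}2+\frac{|y|}r.
\end{equation}
To see this, let $g:=x^mc^k$, $v:=x^{m-1}c^k$ and $w:=y^{-1}x^mc^{k-1}xy$. Then $|v|=f(m-1,k)$ and $|w|=f(m+1,k-1)$, and we have $g=xv=y(wx^{-1})y^{-1}$. Define $h_j:=(xv)^j\,y\,(wx^{-1})^j$. Since $h_{j+1}=x(vh_jw)x^{-1}$, induction gives $|h_r|\le|y|+r(|v|+|w|)$. Moreover, $g^{2r}=h_ry^{-1}$. Finally $|g|\le4K|x|$, so $2r|g|<1/2$, and local homogeneity yields
$$2r|g|=|g^{2r}|\le2|y|+r(|v|+|w|).$$
This proves \eqref{sub}.

Now start a random walk at $(0,K)$, each step of which is $(-1,0)$ or $(1,-1)$ with equal probability. For $2K$ steps it stays in the range where \eqref{sub} holds. It ends at $(S,-S/2)$, where $S$ is a sum of $2K$ independent random signs. As $f(S,-S/2)\le2|S||x|$ and $\mathbb E|S|\le\sqrt{2K}$, we obtain
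$$f(0,K)\le2\sqrt{2K}\,|x|+2K|y|/r.$$
Since $K|c|<1/2$ we have $f(0,K)=K|c|$. Thus
$$|c|\le|x|\bigl(\sqrt{8/K}+80K|y|\bigr)\le163\,|x|\,|y|^{1/3}.\qedhere$$
\end{proof}

\begin{corollary}\label{pow}
For every $a,b\in G$ and $m\ge1$ we have
$$d\bigl((ab)^m,a^mb^m\bigr)\le200\,m|b|\,(m|a|)^{1/3}.$$
\end{corollary}
\begin{proof}
Write $(ab)^m=a^mb_{m-1}\cdots b_1b_0$ with $b_i:=a^{-i}ba^i$, and apply Lemma~\ref{poly} to $d(b,b_i)=|[b^{-1},a^{-i}]|$.
\end{proof}

The next lemma is the last step of the classical proof of Jordan's theorem.

\begin{lemma}\label{jordan}
Let $|x|,|y|\le\eps$, and suppose that all elements of some neighbourhood of $1$ in $G$ commute with $x$ and $y$. Then $x$ and $y$ commute.
\end{lemma}
\begin{proof}
Suppose $c_1:=[x,y]\ne1$. As long as $c_k$ fails to commute with some $z\in\{x,y\}$, let $c_{k+1}:=[c_k,z]$. By Lemma~\ref{poly} we have $|c_{k+1}|\le|c_k|/5$, so our assumption forces this process to stop. Its last term is an element $c\neq 1$ in the centre of $\langle x,y\rangle$, of the form $c=[a,z]$ with $a\in\langle x,y\rangle$ and $z\in\{x,y\}$. Hence $c^m=[a^m,z]$, and so $|c^m|\le2\eps$ for every $m$. This contradicts \eqref{nss}.
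\end{proof}

\section{From norms to Lie algebras}\label{lie}

The aim of this section is to verify the hypothesis of Lemma~\ref{jordan} for periodic groups with an $n$-thin norm (Lemma~\ref{open}).

Throughout, $\Gamma$ is a group that is complete with respect to a locally homogeneous $n$-thin norm. Let $\fg=\fg(\Gamma)$ be the set of continuous homomorphisms $X:\R\to\Gamma$.

Given $X\in\fg$, choose $t_0>0$ such that $|X(t)|<1/4$ on $[0,t_0]$. For $t$ in this interval and $m\ge1$ we have $m|X(t/m)|<1/2$, as otherwise some $X(jt/m)$ with $j\le m$ would have norm at least $1/4$. So $|X(t)|=m|X(t/m)|$. By continuity, there is a number $\|X\|$ such that $|X(t)|=\|X\||t|$ for small $|t|$. Consequently $|X(t)|\le\|X\||t|$ for all $t$. For $g\in\Gamma$ we let $\Ad(g)X:=gXg^{-1}$.

\begin{lemma}\label{banach}
The set $\fg$ is a real Banach Lie algebra with norm $\|\cdot\|$, on which $\Gamma$ acts by isometric automorphisms via $\Ad$. Writing $D_X:=[X,\cdot\,]$, we have
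\begin{enumerate}[(i)]
\item\label{lip} $d(X(t),Y(t))\le|t|\,\|X-Y\|$;
\item\label{adc} $\|\Ad(g)-1\|\le200|g|^{1/3}$;
\item\label{exp} $\Ad(X(t))=e^{tD_X}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Define $(\lambda X)(t):=X(\lambda t)$. Given $X,Y\in\fg$ and a dyadic rational $t$, let
$$Z_k(t):=\bigl(X(2^{-k})Y(2^{-k})\bigr)^{2^kt}$$
for large $k$. Corollary~\ref{pow} with $m=2$ gives $d(Z_k(t),Z_{k+1}(t))=O(|t|2^{-k/3})$, so $Z_k(t)$ converges. The limit $Z$ is a homomorphism with $|Z(t)|\le|t|(\|X\|+\|Y\|)$. Thus it extends to an element of $\fg$, which we call $X+Y$. By Corollary~\ref{pow} and Lemma~\ref{poly}, the three elements
\begin{equation}\label{trot}
(X+Y)(t),\quad X(t)Y(t),\quad Y(t)X(t)
\end{equation}
are at distance $O(|t|^{4/3})$ from each other.

For all $X,Y\in\fg$ and $m\ge1$ we have $d(X(t),Y(t))\le m\,d(X(t/m),Y(t/m))$. So two elements of $\fg$ that agree up to $o(t)$ are equal, and the axioms of a normed vector space follow from \eqref{trot}. Since $\|X-Y\|=\lim_{t\to0}d(X(t),Y(t))/|t|$, the same inequality proves (\ref{lip}).

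By (\ref{lip}), a Cauchy sequence $(X_i)$ converges pointwise to some $X\in\fg$, and $\|X_i-X\|\le\limsup_j\|X_i-X_j\|$. Thus $\fg$ is complete. Clearly $\Ad(g)$ is a linear isometry, and applying Lemma~\ref{poly} to $[X(t),g]$ gives (\ref{adc}).

Hence $t\mapsto\Ad(X(t))$ is a norm-continuous group of operators, and so it equals $e^{tD_X}$ for a bounded operator $D_X$. The map $X\mapsto D_X$ is linear by the Lie product formula. Define $[X,Y]:=D_XY$. As $\Ad(X(t))X=X$, this bracket is alternating. It is therefore continuous in each variable, and hence bounded. It is preserved by $\Ad$, so every $D_X$ is a derivation, which is the Jacobi identity.
\end{proof}

If $[X,[X,Y]]=0$, then $\Ad(X(t))Y=Y+t[X,Y]$. Since $\Ad$ is isometric, we deduce that
\begin{equation}\label{nil}
[X,[X,Y]]=0\quad\text{implies}\quad[X,Y]=0.
\end{equation}

\begin{lemma}\label{torus}
Every abelian subalgebra $\fa$ of $\fg$ has dimension at most $n$, and the closure $T(\fa)$ of $\{X(1)\mid X\in\fa\}$ is a torus.
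\end{lemma}
\begin{proof}
It suffices to consider finite dimensional $\fa$. By Lemma~\ref{banach}~(\ref{exp}), the images of its elements commute, so addition in $\fa$ is pointwise multiplication. Thinness makes cyclic subgroups totally bounded. Hence $X(\R)=X([0,1])X(\Z)$ has compact closure for each $X$. Applying this to a basis of $\fa$, we see that $T(\fa)$ is a compact connected abelian group. It has no small subgroups by \eqref{nss}, so it is a torus.

Its Lie algebra contains $\fa$, and its exponential map is a local isometry for the norm $\|\cdot\|$. As $T(\fa)$ has a dense cyclic subgroup, thinness implies that it can be covered by $Q^n$ balls of radius $3/Q$ for every $Q$. So its dimension is at most $n$.
\end{proof}

\begin{lemma}\label{findim}
The Lie algebra $\fg$ is finite dimensional.
\end{lemma}
\begin{proof}
Let $\ft$ be a maximal abelian subalgebra, and $T:=T(\ft)$. By maximality, $\ft$ is the Lie algebra of $T$. The weights $\alpha$ of the action of $T$ on $\fg_\C$ lie in a lattice, and they satisfy $|\alpha(H)|\le\|D_H\|$ for $H\in\ft$. So there are finitely many of them. The weight spaces $\fg_\alpha$ span a dense subspace and are the images of bounded projections, and thus $\fg_\C=\bigoplus_\alpha\fg_\alpha$. Moreover, $\fg_0=\ft_\C$ by maximality. It remains to prove that $\dim\fg_\alpha\le n$ for $\alpha\ne0$.

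Pick $0\ne E\in\fg_\alpha$. Then $\bar E\in\fg_{-\alpha}$ and $[E,\bar E]\in\ft_\C$. We claim that $\alpha([E,\bar E])\ne0$. If not, then $[E,\bar E]$ commutes with $E$ and $\bar E$. By \eqref{nil}, the real vectors $E+\bar E$ and $i(E-\bar E)$ then span an abelian subalgebra $\fa$. This subalgebra is $T$-invariant, so $T$ acts by automorphisms on the torus $T(\fa)$. Being connected, $T$ must act trivially, contradicting $\alpha\ne0$.

Thus $E$, $\bar E$ and $[E,\bar E]$ span a copy of $\mathfrak{sl}_2(\C)$, for which the vectors of $\fg_\alpha$ have weight $2$. If $\dim\fg_\alpha>n$, then the map $[\bar E,\cdot\,]:\fg_\alpha\to\ft_\C$ vanishes on some $F\ne0$. As there are finitely many weights, $[E,\cdot\,]$ is nilpotent. So $F$ generates a finite dimensional $\mathfrak{sl}_2(\C)$-module of lowest weight $2$, and no such module exists.
\end{proof}

The following lemma takes the place of local compactness.

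\begin{lemma}\label{compact}
Let $g_i\in\Gamma$, and let $m_i\to\infty$ be integers with $m_i|g_i|\le\eps$. Then there is $X\in\fg$ with $\|X\|\le\eps$ such that, along a subsequence, $g_i^{\lfloor tm_i\rfloor}\to X(t)$ for every $t$.
\end{lemma}
\begin{proof}
We claim that for each $t$ the sequence $\bigl(g_i^{\lfloor tm_i\rfloor}\bigr)$ is totally bounded. If not, then after passing to a subsequence its terms have pairwise distances at least some $\eta>0$. For each $j\ge0$, the formula
$$X_j(s):=\bigl(g_{i+j}^{\lfloor sm_{i+j}\rfloor}\bigr)_i$$
defines an element of $\fg(\Gamma^*)$ of norm at most $\eps$. The points $X_j(t)$ have pairwise distances at least $\eta$. But $\fg(\Gamma^*)$ is finite dimensional by Lemma~\ref{findim}, applied to the ultrapower $\Gamma^*$, and so this contradicts Lemma~\ref{banach}~(\ref{lip}).

Hence some subsequence converges for all rational $t$. Since
$$d\bigl(g_i^{\lfloor sm_i\rfloor},g_i^{\lfloor tm_i\rfloor}\bigr)\le\eps|s-t|+|g_i|,$$
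it converges for all $t$, and the limit is an $\eps$-Lipschitz homomorphism.
\end{proof}

So far we have not used periodicity in this section. It enters now.

\begin{lemma}\label{open}
Suppose $\Gamma$ has a dense periodic subgroup $G$. Then $\Gamma$ has an open subgroup $T$ that commutes with every element of norm at most $\eps$.
\end{lemma}
\begin{proof}
By Lemma~\ref{findim} and Schur's theorem, $\Ad(G)$ has an abelian subgroup of finite index. So its closure in $GL(\fg)$ has an abelian identity component. This closure contains $\Ad(\Gamma)$ by Lemma~\ref{banach}~(\ref{adc}), and hence the operators $D_X$ commute. Thus every bracket $[X,Y]$ is central, and $\fg$ is abelian by \eqref{nil}. Let $T:=T(\fg)$. This is a normal subgroup of $\Gamma$, and a (possibly trivial) torus with Lie algebra $\fg$.

Suppose $|x|\le\eps$. Conjugation by $x$ is an automorphism of $T$, so $\Ad(x)-1$ is an integer matrix in a suitable basis. Its operator norm is at most $1/5$, so its powers tend to $0$, and it is nilpotent. As $\Ad(x)$ is an isometry, it follows that $\Ad(x)=1$. So $x$ commutes with $T$.

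It remains to show that $T$ is open. If not, then there are $g_i\in\Gamma\setminus T$ with $g_i\to1$. Multiplying $g_i$ by the inverse of a closest element of $T$, we may assume that $|g_i|=d(g_i,T)>0$. Let $m_i:=\lfloor\eps/|g_i|\rfloor$, and pass to a subsequence with limit $X$ as in Lemma~\ref{compact}. Put $z_i:=g_i^{-1}X(1/m_i)$. Since $X(1/m_i)\in T$, we have $|g_i|\le|z_i|\le2\eps/m_i$. As $X(1)=(g_iz_i)^{m_i}$, Corollary~\ref{pow} and local homogeneity give
$$d\bigl(g_i^{m_i},X(1)\bigr)\ge|z_i^{m_i}|-\tfrac15m_i|z_i|=\tfrac45m_i|z_i|\ge\tfrac45m_i|g_i|.$$
The right hand side tends to $4\eps/5$, which contradicts $g_i^{m_i}\to X(1)$.
\end{proof}

\section{Proof of Theorems~\ref{main} and~\ref{marg} and Corollary~\ref{cor}}

\begin{proof}[Proof of Theorem~\ref{marg}]
The norm $\gamma$ is locally homogeneous on $G$ by Lemma~\ref{homog}. If $G$ satisfies the law $g^N=1$, this forces $N\gamma(g)\ge1/2$ for every $g\ne1$. So $\{1\}$ is open in $G$, and Lemma~\ref{jordan} applies.

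If $M=\CP^n$, then $\gamma$ is also $n$-thin on $G$ by Lemma~\ref{thin}. Applying Lemma~\ref{open} to the completion of $G$, we see that the hypothesis of Lemma~\ref{jordan} holds again.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $A$ be the subgroup generated by $\{g\in G\mid\gamma(g)\le\eps\}$. It is normal because $\gamma$ is invariant under conjugation, and abelian by Theorem~\ref{marg}. Given $g\in G$, apply Lemma~\ref{thin} with $Q=C$ to the list $g^0,g^1,\ldots,g^{C^n}$. As $2/C=\eps$, we obtain $g^k\in A$ for some $1\le k\le C^n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Let $A$ be as in Theorem~\ref{main}. In case (\ref{cA}), the order of $gA$ divides the order of $g$ and is at most $C^n$, so it equals $1$. Thus $G=A$ is a finitely generated periodic abelian group, which is finite.

\medskip
In case (\ref{cB}), let $\bar A:=\bigcap_NAN$, where $N$ ranges over the normal subgroups of finite index. The commutator subgroup of $\bar A$ lies in every $N$, so $\bar A$ is abelian. The quotient $G/\bar A$ is residually finite and has bounded exponent, so it is finite by Theorem~\ref{groups}~(\ref{zel}). Hence $\bar A$ is finitely generated, and therefore finite as well.

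\medskip
In case (\ref{cC}) it suffices, by Theorem~\ref{groups}~(\ref{orb}), to find a finite orbit. We have $A\ne1$, so $A$ contains an element $a$ of some prime order $p$. The conjugates of $a$ generate an elementary abelian $p$-group, which is finite by Theorem~\ref{groups}~(\ref{msu}). Thus $G$ has a subgroup $G_0$ of finite index that centralises $a$ and preserves each component of $\Fix(a)$.

By \eqref{eq} we have $\ell(a)=\gamma(a)>0$, so there are at least two such components. Their Betti numbers sum to $n+1\le5$ by Lemma~\ref{vis}, so those of some component $F$ sum to at most $2$. A closed symplectic manifold of dimension $2k$ has at least $k+1$ non-zero Betti numbers, and hence $F$ is a point or a 2-sphere. If it is a point we are done.

Otherwise the action of $G_0$ on $F$ preserves an area form. After rescaling this form, its image is a finitely generated periodic subgroup $H$ of $\Ham(\CP^1)$. If $H$ has an element of order greater than $C$, then we repeat the above argument for $H$ with $n=1$; this time both components are points, and we obtain a finite orbit. If not, then $H$ has bounded exponent, and it is finite by \cite{HKR}. In either case $G_0$, and hence $G$, has a finite orbit.
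\end{proof}

\end{document}
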